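\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}
\newcommand{\IH}{\mathbb H}
\newcommand{\IP}{\mathbb P}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\ko}{\mathcal O}
\newcommand{\kp}{\mathcal P}
\newcommand{\kq}{\mathcal Q}
\newcommand{\Db}{\mathcal D^b}
\newcommand{\bt}{\boxtimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GLT}{\widetilde{Gl}{}_2^+(\IR)}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
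\DeclareMathOperator{\ch}{ch}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sred}{\Stab^\dagger_{\mathrm{red}}}

\title[Products of stability conditions]{Products of stability conditions and the K\"ahler moduli space of a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective K3 surface and $Y$ a smooth projective variety. We show that every stability condition in Bridgeland's component $\Stab^\dagger(X)$ has a product with every stability condition in a large volume component of $\Stab(Y)$. Central charges multiply, and exterior products of semi-stable objects are semi-stable. As a consequence, all of $\Stab^\dagger(X)$ injects into the stability manifold of every Hilbert scheme of points on $X$.

The product is first constructed near a cusp. Its deformations are controlled by bounded plurisubharmonic functions on the K\"ahler moduli space, and such functions are constant. An appendix treats products with the projective line.
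\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective K3 surface and $\Stab^\dagger(X)$ the component of its stability manifold constructed by Bridgeland \cite{Bri08}. The central charge of $\sigma\in\Stab^\dagger(X)$ is the Mukai pairing with a vector $\Omega\in N(X)_\IC$. We call $\sigma$ \emph{reduced} if $\Omega^2=0$. The reduced stability conditions form a connected complex submanifold $\Sred(X)$, and by the work of Bridgeland and Hartmann \cite{Har}
\[
\Aut^\dagger(\Db(X))\setminus \Sred(X)/\IC\;\cong\; KM_0(X).
\]
Here $\Aut^\dagger$ denotes the auto-equivalences respecting $\Stab^\dagger(X)$, and $KM_0(X)$ is the complement of a divisor in the K\"ahler moduli space $KM(X)$. The latter is a quasi-projective variety. Its standard cusps correspond to the Fourier--Mukai partners of $X$ by a theorem of Ma \cite{Ma}, and the stability conditions near these cusps were studied in \cite{Har}.

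In physics, a point of $KM_0(X)$ stands for a conformal field theory, and such theories have tensor products and symmetric powers. One therefore expects that the K\"ahler moduli spaces of two K3 surfaces $X$ and $X'$ parametrize stability conditions on $X\times X'$, and that $KM_0(X)$ parametrizes stability conditions on the Hilbert schemes $X^{[n]}$. The axioms of a stability condition provide no such operations. The aim of this paper is to construct them.

\subsection{Products}
Y.~Liu \cite{Liu} constructed products of stability conditions when one factor is a curve. For products of curves see also \cite{LMPSZ}, \cite{HS} and \cite{Fan}. Building on this, C.~Li \cite{Li} proved that every smooth projective variety carries stability conditions near its large volume limit. They satisfy the support property for the full numerical Grothendieck group by \cite{LLL} and \cite{Che}. Li's method needs the volume to be large compared with the equations of a projective embedding. To our knowledge, products of arbitrary stability conditions in Bridgeland's components were not known for any pair of K3 surfaces.

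We go through a version of Li's construction in Section \ref{sec:large}. A connected component of $\Stab(Y)$ which contains the resulting stability conditions is called a \emph{large volume component}. For a K3 surface, Bridgeland's component is one. Our main result holds on the whole of these components.

\begin{thm*}[\ref{main}]
Let $X$ be a projective K3 surface, $Y$ a smooth projective variety and $T\subset\Stab(Y)$ a large volume component. There is a holomorphic map
\[
\Stab^\dagger(X)\times T\longrightarrow\Stab(X\times Y),\qquad(\sigma,\tau)\mapsto\sigma\bt\tau,
\]
into a large volume component, with the following properties.
\begin{enumerate}
\item The central charge of $\sigma\bt\tau$ is $Z_\sigma\bt Z_\tau$.
\item If $F$ is $\sigma$-semi-stable and $G$ is $\tau$-semi-stable, then $F\bt G$ is semi-stable of phase $\phi(F)+\phi(G)$.
\item The map commutes with the derived equivalences of either factor which respect these components.
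\end{enumerate}
\end{thm*}

In particular, the product of the two K\"ahler moduli spaces is realized by stability conditions on the Calabi--Yau fourfold $X\times X'$. The theorem says nothing about components of $\Stab(Y)$ which do not reach a large volume limit.

\subsection{Hilbert schemes}
The first stability conditions on Hilbert schemes of K3 surfaces were found in \cite{LMPSZ}, for Kummer surfaces of products of elliptic curves. Iterating the product, we obtain the expected symmetric powers for every K3 surface and every point of $\Stab^\dagger(X)$.

\begin{thm*}[\ref{hilb}]
For every projective K3 surface $X$ and every $n\geq1$ there is an injective holomorphic map
\[
\Stab^\dagger(X)\longrightarrow\Stab(X^{[n]}),\qquad\sigma\mapsto\sigma^{[n]}.
\]
It is equivariant for $\Aut^\dagger(\Db(X))$. Under the McKay correspondence, the central charge of $\sigma^{[n]}$ is $Z_\sigma^{\bt n}$.
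\end{thm*}

\subsection{The role of the cusp}
The relative form of Li's construction gives $\sigma\bt\tau$ when one factor is close to the large volume limit and the other is arbitrary. So we start with a family on a cross in $\Sred(X)\times T$, and we have to extend it to the whole product. This is reminiscent of the cross theorems of Hartogs and Siciak in complex analysis.

The distance over which $\sigma\bt\tau$ can be deformed in the second variable is governed by a supremum over all semi-stable objects on $X\times Y$. We do not estimate these objects directly. Instead we show that the supremum is a plurisubharmonic function of $\sigma$ (Proposition \ref{psh}). It is bounded and invariant under auto-equivalences, so it descends to the quasi-projective variety $KM_0(X)$ and must be constant. It can therefore be computed near the cusp. Hartmann's theorem that $\Aut^\dagger(\Db(X))$ acts through an arithmetic group is essential here.

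The argument applies to every family of stability conditions with a cusp and a Liouville property. We prove it in this generality in Theorem \ref{extension}.

\subsection{Notation}
Varieties are smooth, connected and projective over $\IC$, and functors are derived. We write $N(V)$ for the numerical Grothendieck group of $V$ and $N(V)^*=\Hom(N(V),\IC)$. Each $W\in N(V)^*$ has the form $\chi(a\otimes-)$ with $a\in N(V)_\IC$. If $W'=\chi(a'\otimes-)$ on $V'$, we put
\[
W\bt W'=\chi((a\bt a')\otimes-)\in N(V\times V')^*.
\]

A pre-stability condition $\sigma=(Z,\kp)$ consists of a central charge $Z\in N(V)^*$ and a compatible slicing \cite{Bri07}. We denote by $\phi^\pm_\sigma(E)$ the extremal phases and by $m_\sigma(E)$ the mass of an object. For $W\in N(V)^*$ let
\[
\|W\|_\sigma=\sup_{E\text{ semi-stable}}\frac{|W(E)|}{|Z(E)|}=\sup_{E\neq0}\frac{|W(E)|}{m_\sigma(E)}.
\]
The \emph{support property} says that $\|W\|_\sigma<\infty$ for all $W$. The pre-stability conditions which satisfy it form the manifold $\Stab(V)$. We use the distance
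\[
d(\sigma,\sigma')=\sup_{E\neq0}\max_\pm|\phi^\pm_\sigma(E)-\phi^\pm_{\sigma'}(E)|.
\]
Finally, $\IH$ is the upper half plane, and $y$ denotes the imaginary part of $z\in\IH$.

\section{Stability conditions in families}\label{sec:families}

In this section we collect the facts on deformations that we need. We then prove a maximum principle for holomorphic families of stability conditions.

\subsection{Deformations}
The central charge map $\Stab(V)\to N(V)^*$ is a local isomorphism. Hence two continuous maps from a connected space to $\Stab(V)$ coincide if they have the same central charges and agree at one point. We refer to this as \emph{uniqueness of lifts}. A continuous family with holomorphic central charge is holomorphic.

The functions $\phi^\pm_\sigma(E)$ and $\log m_\sigma(E)$ are continuous in $\sigma$, uniformly in $E$ \cite[Prop.\ 8.1]{Bri07}. In particular $\|W\|_\sigma$ is continuous in $(\sigma,W)$. For a fixed object, semi-stability is a closed condition on $\sigma$ and stability is an open one (cf.\ \cite[Sec.\ 9]{Bri08}). Mass is subadditive in exact triangles \cite[Prop.\ 3.3]{Ike}.

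\begin{thm}[{\cite[Prop.\ A.5]{BMS}}]\label{deform}
Let $\sigma=(Z_0,\kp)\in\Stab(V)$, and let $Q$ be a quadratic form on $N(V)_\IR$ which is non-negative on $\sigma$-semi-stable objects. Let $Z_t$ be a path such that $Q$ is negative definite on each $\ker Z_t$. Then $Z_t$ lifts to a path $\sigma_t$ starting at $\sigma$, and $Q$ is non-negative on all $\sigma_t$-semi-stable objects.
\end{thm}

\begin{lem}\label{variation}
Let $\sigma_t$, $t\in[0,1]$, be a path with central charge $Z_t=Z+tW$, and let $E\neq0$. Then $m_t(E)$ and $\phi^\pm_t(E)$ are piecewise analytic. For all but finitely many $t$ we have
\[
\Big|\frac{d}{dt}\log m_t(E)\Big|\leq\|W\|_{\sigma_t},\qquad
\pi\frac{d}{dt}\phi_t^\pm(E)=\Im\frac{W(A^\pm)}{Z_t(A^\pm)}
\]
for some $\sigma_t$-stable objects $A^\pm$.
\end{lem}

\begin{proof}
On $[0,1]$ the mass of $E$ is bounded and the support property holds with a uniform constant. So only finitely many tuples of classes occur as the classes of the stable factors of $E$. Locally in $t$, each of our functions is thus a continuous selection from finitely many analytic functions, of the form $\sum_j|Z_t(v_j)|$ or $\frac1\pi\arg Z_t(v)$. Two different such functions agree only on a discrete set. Near any other $t$, our function is the one given by the $\sigma_t$-stable factors of $E$, and we can differentiate.
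\end{proof}

\begin{lem}\label{linear}
Let $\sigma=(Z,\kp)\in\Stab(V)$ and $\eps=\|W\|_\sigma<1$. The segment $Z+tW$, $t\in[0,1]$, lifts to a path starting at $\sigma$. Its endpoint, denoted by $\sigma+W$, depends continuously on $(\sigma,W)$ and satisfies
\[
1-\eps\leq\frac{m_{\sigma+W}}{m_\sigma}\leq\frac1{1-\eps},\qquad
d(\sigma,\sigma+W)\leq-\frac1\pi\log(1-\eps).
\]
\end{lem}

\begin{proof}
On the maximal interval where the lift $\sigma_t$ exists, put $I(t)=\int_0^t\|W\|_{\sigma_s}ds$. Lemma \ref{variation} gives $|\log(m_t/m_0)|\leq I(t)$ and $\pi\, d(\sigma,\sigma_t)\leq I(t)$. The first inequality implies $I'\leq\eps e^I$, so $e^{-I(t)}\geq1-\eps t$. This proves the estimates. It also shows that the support property holds with a uniform constant $C$ along the path. Theorem \ref{deform}, applied to the forms $C^2|Z_t|^2-|\cdot|^2$, then extends the lift to $[0,1]$. Lifts of paths under a local homeomorphism of Hausdorff spaces vary continuously wherever they exist.
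\end{proof}

Following Halpern-Leistner and Robotis \cite{HLR}, we say that a pre-stability condition has a \emph{mass-Hom bound} if for every $A\in\Db(V)$ there is a constant $C_A$ with
\[
\sum_j\dim\Hom(A,E[j])\leq C_A\,m_\sigma(E)\quad\text{for all }E.
\]
It suffices to check this for $A$ in a set which generates $\Db(V)$ as a thick subcategory. The bound gives $\|\chi(A,-)\|_\sigma\leq C_A$, so it implies the support property, as observed by Cheng \cite{Che}. If it holds at one point of $\Stab(V)$, it holds on the whole component, since masses are uniformly comparable.

\subsection{A maximum principle}
Let $\Phi\colon\Db(V)\to\Db(V')$ be an exact functor, $\sigma\in\Stab(V)$ and $\sigma'\in\Stab(V')$. We measure how far $\Phi$ raises and lowers phases by
\[
\delta^+(\Phi;\sigma,\sigma')=\sup_E\big(\phi^+_{\sigma'}(\Phi E)-\phi^+_\sigma(E)\big),\quad
\delta^-(\Phi;\sigma,\sigma')=\sup_E\big(\phi^-_\sigma(E)-\phi^-_{\sigma'}(\Phi E)\big).
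\]
Here $E$ runs over the objects with $\Phi E\neq0$. It is enough to take stable $E$. Moving $\sigma$ or $\sigma'$ changes $\delta^\pm$ by at most the distance moved.

\begin{prop}\label{psh}
Let $\sigma_b\in\Stab(V)$, $\sigma'_b\in\Stab(V')$ and $W_b\in N(V)^*$ be holomorphic families over a complex manifold $B$.
\begin{enumerate}
\item The function $\|W_b\|_{\sigma_b}$ is continuous and plurisubharmonic.
\item Each of the functions $\delta^\pm(\Phi;\sigma_b,\sigma_b')$ is continuous and plurisubharmonic, provided it is finite.
\end{enumerate}
\end{prop}

The proof passes to a Jordan--H\"older factor at each wall, as is done for quadratic inequalities in \cite[App.\ A]{BMS}.

\begin{proof}
We first note that $\phi^+_{\sigma'_b}(A)$ is plurisubharmonic for every $A\neq0$. Given $b_0$, choose a $\sigma'_{b_0}$-stable object $A'$ of phase $\phi^+(A)$ with a non-zero map to $A$. It stays stable near $b_0$. Its phase is then a pluriharmonic minorant of $\phi^+_{\sigma'_b}(A)$ with the same value at $b_0$, and the sub-mean value inequality follows. Dually, $-\phi^-_{\sigma'_b}(A)$ is plurisubharmonic.

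Let $B_E\subset B$ be the closed set where $E$ is $\sigma_b$-semi-stable. On it we consider one of the continuous functions
\[
f_E=\frac{|W_b(E)|}{|Z_b(E)|},\qquad f_E=\phi^+_{\sigma'_b}(\Phi E)-\phi_{\sigma_b}(E),\qquad f_E=\phi_{\sigma_b}(E)-\phi^-_{\sigma'_b}(\Phi E).
\]
In the last two cases we discard the objects with $\Phi E=0$. In all three cases:
\begin{enumerate}
\item[(a)] $f_E$ is plurisubharmonic on the open set where $E$ is stable;
\item[(b)] for $b\in B_E$, some $\sigma_b$-stable factor $E'$ of $E$ has $f_{E'}(b)\geq f_E(b)$.
\end{enumerate}
In the first case (b) holds because $W_b(E)/Z_b(E)$ is a convex combination of the corresponding ratios for the factors. In the others it holds because $\Phi E$ is an iterated extension of their images.

The function $f(b)=\sup\{f_E(b)\mid b\in B_E\}$ is continuous, and we have to show that it is plurisubharmonic. Let $\Delta\subset B$ be a closed holomorphic disc. Let $h$ be continuous on $\Delta$ and harmonic in its interior, with $f\leq h$ on $\partial\Delta$. By the support property there is a $c>0$ with $|Z_b(E)|\geq c$ whenever $b\in\Delta\cap B_E$. Fix $\eps>0$ and put
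\[
g_E=f_E-h-\eps\log\frac{|Z_b(E)|}{c},\qquad M=\sup_E\sup_{\Delta\cap B_E}g_E<\infty.
\]
Since $f-h$ is bounded, there is an $R>c$ such that $g_E(b)>M-1$ implies $|Z_b(E)|\leq R$. If such an $E$ is strictly semi-stable at $b$, the factor $E'$ from (b) has
\[
|Z_b(E')|\leq|Z_b(E)|-c\leq(1-c/R)\,|Z_b(E)|.
\]
Thus $g_{E'}(b)\geq g_E(b)+\eta$, where $\eta=-\eps\log(1-c/R)>0$. It follows that $E$ is stable at $b$ whenever $g_E(b)>M-\min(1,\eta)$.

Take any $E$ for which the maximum of $g_E$ on the compact set $\Delta\cap B_E$ exceeds $M-\min(1,\eta)$. Then $E$ is stable at every point where the maximum is attained. By (a), the set of these points is open in the interior of $\Delta$. As it is also compact, it meets $\partial\Delta$, where $g_E\leq0$. Hence $M\leq0$. Letting $\eps\to0$ gives $f_E\leq h$ on $\Delta\cap B_E$ for every $E$, so $f\leq h$ on $\Delta$.
\end{proof}

\section{The large volume limit}\label{sec:large}

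We now construct the product when one factor is near the large volume limit. This is Li's construction \cite{Li}, carried out in the presence of a second factor $V$. What matters for us is that the estimates do not depend on the stability condition on $V$.

\subsection{The projective line}
The letter $p$ always denotes the projection to $V$. For $E\in\Db(\IP^1\times V)$ and $k\in\IZ$ let $R_kE=p_*(E\otimes\ko(-k))$. Given $\sigma=(Z,\kp)\in\Stab(V)$, set
\[
\kq_k(I)=\{E\mid R_kE,\ R_{k+1}E\in\kp(I)\},\qquad Z_z=(z\cdot\rk-\deg)\bt Z.
\]
For $z$ in $\IH_k=\IH\cup(k-1,k)$ we put
\[
\alpha_k=\tfrac1\pi\arg(z-k),\qquad\beta_k=1+\tfrac1\pi\arg(z-k+1),\qquad\theta_k=\beta_k-\alpha_k,
\]
with arguments in $[0,\pi]$. Then $0\leq\theta_k<1$, and $\alpha_k=\beta_k=1$ for real $z$.

\begin{prop}\label{line}
For $z\in\IH_k$ there is a unique stability condition $\rho_z\bt\sigma=(Z_z,\kp_z)$ on $\IP^1\times V$ such that
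\begin{equation}\label{window}
\kp_z(\phi)\subset\kq_k([\phi-\beta_k,\phi-\alpha_k])\quad\text{for all }\phi.
\end{equation}
It depends continuously on $(z,\sigma)$. For $z\in\IH$ it is independent of $k$ and has the following properties.
\begin{enumerate}
\item $\|\partial_zZ_z\|_{\rho_z\bt\sigma}\leq1/y$.
\item $\kp_z(\phi)\otimes\ko(-1)\subset\kp_z([\phi-\frac1{\pi y},\phi])$.
\item $m_\sigma(R_kE)\leq C\,m_{\rho_z\bt\sigma}(E)$, where $C$ depends only on $z$ and $k$.
\item $\ko_x\bt\kp(\phi)\subset\kp_z(\phi+1)$ for all $x\in\IP^1$.
\item $\delta^\pm(\id\times\Phi;\rho_z\bt\sigma,\rho_z\bt\sigma')\leq\delta^\pm(\Phi;\sigma,\sigma')$ for every Fourier--Mukai functor $\Phi\colon\Db(V)\to\Db(V')$ and $\sigma'\in\Stab(V')$.
\end{enumerate}
\end{prop}

The proof is given in the appendix. By uniqueness, the construction commutes with derived equivalences of $V$ and with the action of $\IC$.

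Iterating, we obtain $\rho_{z_1}\bt\dots\bt\rho_{z_N}\bt\sigma$ on $(\IP^1)^N\times V$. Permuting the lines has the same effect as permuting the $z_j$. By uniqueness of lifts over $\IH_0^N$, it suffices to check this when all $z_j$ are real. In that case $E$ is semi-stable of phase $\phi+N$ if and only if $p_*(E\otimes\ko(-e))\in\kp(\phi)$ for all $e\in\{0,1\}^N$, which is a symmetric condition. In particular (1) and (2) hold for each of the $N$ lines. When all $z_j$ equal $z$ we write $\rho_z^N\bt\sigma$.

\subsection{Projective varieties}
We use two criteria due to Polishchuk.

\begin{thm}[{\cite[Sec.\ 2]{Pol}, \cite[Prop.\ 3.4]{Li}}]\label{induce}
Let $f\colon V'\to V$ be a finite morphism.
\begin{enumerate}
\item Let $f$ be surjective and $(Z,\kp)\in\Stab(V')$, with $f^*f_*\kp(\phi)\subset\kp(\leq\phi)$ for all $\phi$. Then $Z\circ f^*$ and the categories $\{E\mid f^*E\in\kp(\phi)\}$ form a stability condition on $V$.
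\item Let $(Z,\kp)\in\Stab(V)$, with $f_*\ko_{V'}\otimes\kp(\phi)\subset\kp(\geq\phi)$ for all $\phi$. Then $Z\circ f_*$ and the categories $\{E\mid f_*E\in\kp(\phi)\}$ form a pre-stability condition on $V'$.
\end{enumerate}
\end{thm}

Let $\iota\colon Y\to P=\IP^{N_1}\times\dots\times\IP^{N_r}$ be a closed embedding and $N=\dim P$. Let $q\colon(\IP^1)^N\to P$ be the quotient by $S_{N_1}\times\dots\times S_{N_r}$. We use the same letters for the products of these maps with $\id_V$.

By \cite[Cor.\ 4.2]{Li}, the object $q^*q_*E$ is an iterated extension of objects $w^*E\otimes L_w^{-1}$, where $w$ is a permutation and $L_w$ is a line bundle of non-negative multi-degree. So $\rho^N_z\bt\sigma$ satisfies the first criterion, by its symmetry and Proposition \ref{line}(2). It therefore descends to $P\times V$.

Choose a resolution of $\iota_*\ko_Y$ by sums $L_j$ of line bundles of non-positive multi-degree, with $L_0=\ko_P$. Then $\iota_*\ko_Y$ is a direct summand of the truncated complex $L_{N+1}\to\dots\to L_0$ in $\Db(P)$. By Proposition \ref{line}(2), tensoring with any of these $L_j$ lowers phases by at most one, once $y$ exceeds a bound depending only on $\iota$. For such $y$ the second criterion applies.

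We obtain a pre-stability condition $\lambda_z\bt\sigma$ on $Y\times V$ for which the functor
\[
\Theta=q^*\iota_*\colon\Db(Y\times V)\to\Db((\IP^1)^N\times V)
\]
preserves central charges, phases and Harder--Narasimhan filtrations. If $V$ is a point and $\sigma$ gives the object $\IC$ charge one and phase zero, we denote it by $\lambda_z$. In general its central charge is $Z_{\lambda_z}\bt Z_\sigma$. This construction also commutes with derived equivalences of $V$ and with the action of $\IC$.

\begin{prop}\label{large}
Suppose that $\sigma\in\Stab(V)$ has a mass-Hom bound. Then so does $\lambda_z\bt\sigma$. It lies in $\Stab(Y\times V)$ and depends holomorphically on $(z,\sigma)$. Moreover:
\begin{enumerate}
\item For $A\in\Db(Y)$ there is a constant $C$, independent of $V$ and $\sigma$, such that the functor $\Phi_A=p_*(-\otimes A)$ satisfies
\[
m_\sigma(\Phi_AE)\leq C\,m_{\lambda_z\bt\sigma}(E),\qquad\delta^\pm(\Phi_A;\lambda_z\bt\sigma,\sigma)\leq C.
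\]
\item $\|\partial_z^jZ_{\lambda_z}\bt Z_\sigma\|_{\lambda_z\bt\sigma}\leq j!\,2^je^N y^{-j}$ for all $j\geq0$.
\item $\delta^\pm(\id\times\Phi;\lambda_z\bt\sigma,\lambda_z\bt\sigma')\leq\delta^\pm(\Phi;\sigma,\sigma')$ for every Fourier--Mukai functor $\Phi$. In particular, exterior products of semi-stable objects are semi-stable, and their phases add.
\item Let $\mu_z$ be defined by an embedding $\iota'$ of $V$. For $y\gg0$, the product $\lambda_z\bt\mu_z$ is the stability condition defined by $\iota\times\iota'$. In particular it equals $\mu_z\bt\lambda_z$ after exchanging the factors.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The objects $A$ for which a constant exists form a thick subcategory. If $L$ is a line bundle on $P$, then $p_*(E\otimes\iota^*L)$ is a direct summand of $p_*(\Theta E\otimes q^*L)$. The latter is obtained from $\Theta E$ by applying $N$ functors $R_k$. So $\iota^*L$ lies in the subcategory, by \eqref{window} and Proposition \ref{line}(3). These line bundles generate $\Db(Y)$ \cite{Orl}.

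The objects $A\bt G$ generate $\Db(Y\times V)$, and $\Hom^*(A\bt G,E)=\Hom^*(G,\Phi_{A^\vee}E)$. Hence (1) gives the mass-Hom bound and the support property. Continuity in $(z,\sigma)$ is inherited through $\Theta$.

(2) Let $|w-z|\leq y/2$, and move the $N$ parameters from $z$ to $w$ one at a time. By Lemma \ref{variation} and Proposition \ref{line}(1), each move changes the logarithm of the mass of $\Theta E$ by at most one. Therefore
\[
|(Z_{\lambda_w}\bt Z_\sigma)(E)|\leq e^Nm_{\lambda_z\bt\sigma}(E),
\]
where $Z_{\lambda_w}$ is regarded as a polynomial in $w$. Now apply Cauchy's estimate.

(3) The inequality follows from Proposition \ref{line}(5), since $\Theta$ commutes with $\id\times\Phi$. For the last claim, let $\Phi\colon\Db(pt)\to\Db(V)$ send $\IC$ to a semi-stable object.

(4) Let $\Theta'$ and $N'$ belong to $\iota'$. Let $\Sigma_k$ be the stability condition $\mu_z\bt\rho_z^k$, viewed on $(\IP^1)^k\times V$. It is induced from $\rho_z^{k+N'}$ by $\Theta'$. Since $\Theta'$ commutes with $R_0$ and $R_1$ on the first line, $\Sigma_k$ satisfies \eqref{window} with respect to $\Sigma_{k-1}$. By uniqueness and induction, $\Sigma_N=\rho_z^N\bt\mu_z$. Thus $\lambda_z\bt\mu_z$ is induced from $\rho_z^{N+N'}$ by $\Theta\times\Theta'$.
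\end{proof}

\begin{defn}
A \emph{large volume component} of $\Stab(Y)$ is a connected component which contains the stability conditions $\lambda_z$, $y\gg0$, for some embedding $\iota$.
\end{defn}

All stability conditions in such a component have a mass-Hom bound.

\begin{rem}
Li obtains the stability conditions on $(\IP^1)^N$ from a power of an elliptic curve. They are shown to be algebraic near the real axis in \cite{LLL}, and Proposition \ref{line} starts from the algebraic ones. The component containing Li's stability conditions does not depend on the projective embedding \cite{LLL}, \cite{Che}. We do not use these facts.
\end{rem}

\section{The K\"ahler moduli space}\label{sec:KM}

We need two properties of the K\"ahler moduli space: it satisfies Liouville's theorem, and its large volume cusp is asymptotic to the family $\lambda_z$.

\begin{defn}\label{liouville}
Let $X$ be any variety. A \emph{Liouville family with a cusp} is a connected complex submanifold $B\subset\Stab(X)$, preserved by a subgroup $\Gamma\subset\Aut(\Db(X))\times\IC$, with the following properties.
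\begin{enumerate}
\item[(L)] Every $\Gamma$-invariant continuous plurisubharmonic function on $B$ which is bounded above is constant.
\item[(C)] For some embedding of $X$ there are finitely many continuous functions $c_j(y)=o(y^j)$ such that, for $y\gg0$,
\[
\sigma_y:=\lambda_{iy}+W_y\in B,\qquad\text{where }W_y=\sum_jc_j(y)\,\partial_z^jZ_{\lambda_z}\big|_{z=iy}.
\]
\end{enumerate}
\end{defn}

By Proposition \ref{large}(2) the norm of $W_y$ tends to zero, so $\sigma_y$ is defined for large $y$. For the rest of this section $X$ is a K3 surface. We use the following results.

\begin{thm}[Bridgeland, Hartmann]\label{k3}
Let $\kp_0(X)\subset N(X)_\IC$ be the set of vectors which span a positive two-plane and are not orthogonal to any class of square $-2$.
\begin{enumerate}
\item $\Stab^\dagger(X)$ is a Galois cover of a component $\kp_0^+(X)$ of $\kp_0(X)$. Its deck transformations are auto-equivalences \cite[Thm.\ 1.1]{Bri08}.
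\item A stability condition lies in $\Stab^\dagger(X)$ if its central charge lies in $\kp_0(X)$ and all skyscraper sheaves are stable of the same phase \cite[Sec.\ 10, 11]{Bri08}.
\item The image of $\Aut^\dagger(\Db(X))$ in $O(N(X))$ has finite index \cite[Sec.\ 3 and Appendix]{Har}.
\end{enumerate}
\end{thm}

The group $\GLT$ acts freely on $\Stab^\dagger(X)$, and each orbit meets $\Sred(X)$ in a single $\IC$-orbit. Every element of $Gl_2^+(\IR)$ is uniquely a complex scalar followed by a map $\zeta\mapsto\zeta+u\bar\zeta$ with $|u|<1$. Hence
\begin{equation}\label{disc}
\Sred(X)\times\{|u|<1\}\longrightarrow\Stab^\dagger(X),\qquad(\sigma,u)\mapsto\sigma+u\overline{Z}_\sigma
\end{equation}
is a homeomorphism. In particular $\Sred(X)$ is connected.

\begin{prop}\label{k3liouville}
The manifold $\Sred(X)$, with $\Gamma=\Aut^\dagger(\Db(X))\times\IC$, is a Liouville family with a cusp. In particular $\Stab^\dagger(X)$ is a large volume component.
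\end{prop}

\begin{proof}
(L) Let $\mathfrak D^+\subset\IP(N(X)_\IC)$ be the component of $\{\Omega^2=0,\ \Omega.\overline\Omega>0\}$ to which $\Sred(X)$ maps. By Theorem \ref{k3}(1), an invariant function descends to the complement of a locally finite union of divisors in $\mathfrak D^+$. A plurisubharmonic function which is bounded above extends uniquely across divisors. By Theorem \ref{k3}(3), the extension is invariant under a torsion free subgroup $\Gamma'\subset O(N(X))$ of finite index. The quotient $\Gamma'\setminus\mathfrak D^+$ is smooth and quasi-projective \cite{BB}. So the function extends to a smooth projective compactification, and it is constant.

(C) Embed $X$ into $\IP^N$ with hyperplane class $H$. By construction
\[
Z_{\lambda_z}(F)=(-1)^NN!\int_{\IP^N}e^{-zH}\ch(\iota_*F).
\]
On $X$ we have $\mathrm{td}(\IP^N)^{-1}=e^{-(N+1)H/2}\,(1+\frac{N+1}{24}H^2)$. So the Grothendieck--Riemann--Roch theorem gives, in terms of the Mukai vector $v(F)$,
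\[
Z_{\lambda_z}(F)=c\,\big(\exp(wH).v(F)-\kappa\rk F\big),
\]
where $c=(-1)^{N+1}N!$, $w=z+\frac{N+1}2$ and $\kappa=1+\frac{N+1}{24}H^2$. It follows that
\[
Z_{\lambda_z}-\frac{\kappa}{H^2}\,\partial_z^2Z_{\lambda_z}=c\,\exp(wH).v(-),
\]
which is a reduced central charge. We take $c_2=-\kappa/H^2$ and $c_j=0$ otherwise. It remains to see that $\lambda_z\in\Stab^\dagger(X)$, and by connectedness one value of $z$ suffices.

Write $w=x+iy$. The charge $Z_{\lambda_z}$ lies in the $Gl_2^+(\IR)$-orbit of $\exp(xH+iy'H)$, where $y'^2=y^2-2\kappa/H^2$. This vector belongs to $\kp_0(X)$ once $y'^2H^2>2$. By Proposition \ref{line}(4), all sheaves of finite length on $(\IP^1)^N$ are semi-stable of phase $N$. Hence so are the skyscraper sheaves on $X$. For a Mukai vector $v=(r,l,s)$ we have
\[
Z_{\lambda_z}(v)/Z_{\lambda_z}(0,0,1)=s-w\,H.l+r\,(w^2H^2/2+\kappa).
\]
For $z$ outside a countable union of real curves, this ratio is real only if $r=H.l=0$, and then it is an integer. The ratios of the stable factors of a skyscraper sheaf are positive and add up to one. So there is only one factor, and Theorem \ref{k3}(2) applies.
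\end{proof}

\section{Products of stability conditions}\label{sec:products}

In this section we prove the main theorem. In the first two subsections $X$ is any variety and $B\subset\Stab(X)$ is a Liouville family with a cusp. By (C), the family $B$ lies in a large volume component.

\subsection{Extension from the cross}
Let $T\subset\Stab(Y)$ be a large volume component, containing the stability conditions $\mu_z$ of some embedding. Fix a sufficiently large $y_0$ and put $\mu=\mu_{iy_0}$. Proposition \ref{large} provides two families on $X\times Y$:
\begin{align*}
M(\sigma)&=\mu\bt\sigma\quad\text{(with the factors exchanged)},\\
L_y(\tau)&=(\lambda_{iy}\bt\tau)+W_y\bt Z_\tau.
\end{align*}
The first is defined for all $\sigma\in\Stab(X)$ with a mass-Hom bound. The second is defined for $\tau\in T$ and $y\geq y_0$, and has central charge $Z_{\sigma_y}\bt Z_\tau$. Indeed, by Proposition \ref{large}(2) the norm of $W_y\bt Z_\tau$ tends to zero uniformly in $\tau$. Lemma \ref{linear} also shows that
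\begin{equation}\label{asymptotic}
d(L_y(\tau),\lambda_{iy}\bt\tau)\to0\quad\text{as }y\to\infty.
\end{equation}
By Proposition \ref{large}(4) we have $M(\lambda_{iy_0})=\lambda_{iy_0}\bt\mu$. Uniqueness of lifts, along the segment from $\lambda_{iy_0}$ to $\sigma_{y_0}$, then gives
\begin{equation}\label{cross}
M(\sigma_{y_0})=L_{y_0}(\mu).
\end{equation}

\begin{thm}\label{extension}
There is a unique holomorphic map
\[
B\times T\longrightarrow\Stab(X\times Y),\qquad(\sigma,\tau)\mapsto\sigma\bt\tau
\]
with central charge $Z_\sigma\bt Z_\tau$ and $\sigma\bt\mu=M(\sigma)$. It is $\Gamma$-equivariant and satisfies $\sigma_y\bt\tau=L_y(\tau)$. For fixed $\tau$, the distance $d(\sigma\bt\tau,\sigma\bt\mu)$ is bounded on $B$.
\end{thm}

\begin{proof}
Call $\tau\in T$ \emph{good} if there is a holomorphic map $\Sigma_\tau\colon B\to\Stab(X\times Y)$ with central charge $Z_\sigma\bt Z_\tau$ such that
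\begin{enumerate}
\item[(a)] $\Sigma_\tau(\sigma_{y_0})=L_{y_0}(\tau)$;
\item[(b)] $\Sigma_\tau$ is $\Gamma$-equivariant;
\item[(c)] for each $W\in N(Y)^*$, the function $\|Z_\sigma\bt W\|_{\Sigma_\tau(\sigma)}$ is bounded on $B$.
\end{enumerate}
Such a map is unique by (a). We show in three steps that every $\tau$ is good.

\emph{Step 1: The point $\mu$ is good.} Take $\Sigma_\mu=M$. It is equivariant, and (a) is \eqref{cross}. For (c) we may assume $W=\chi(A\otimes-)$ with $A\in\Db(Y)$. By Proposition \ref{large}(1),
\[
|(Z_\sigma\bt W)(E)|=|Z_\sigma(\Phi_AE)|\leq m_\sigma(\Phi_AE)\leq C\,m_{M(\sigma)}(E),
\]
with $C$ independent of $\sigma$.

\emph{Step 2: If $\tau$ is good, the function in (c) is constant.} It is continuous and plurisubharmonic by Proposition \ref{psh}, and invariant by (b). So (L) applies, and (a) gives
\begin{equation}\label{constant}
\|Z_\sigma\bt W\|_{\Sigma_\tau(\sigma)}=\|Z_{\sigma_{y_0}}\bt W\|_{L_{y_0}(\tau)}=:n_\tau(W)\quad\text{for all }\sigma\in B.
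\end{equation}
The right hand side is defined and continuous on all of $T\times N(Y)^*$, whether or not $\tau$ is good.

\emph{Step 3: The good locus is open and closed.} By continuity of $n$, every point of $T$ has an open neighborhood $U$ which maps homeomorphically onto a convex set of central charges, and on which
\[
n_\tau(Z_{\tau'}-Z_\tau)\leq\tfrac12\quad\text{for all }\tau,\tau'\in U.
\]
Suppose that $U$ contains a good point $\tau$. By \eqref{constant} and Lemma \ref{linear} we can define
\[
\Sigma_{\tau'}(\sigma)=\Sigma_\tau(\sigma)+Z_\sigma\bt(Z_{\tau'}-Z_\tau)\quad\text{for all }(\sigma,\tau')\in B\times U.
\]
This family is continuous, hence holomorphic. It satisfies (a) and (b) by uniqueness of lifts along the segment from $\tau$ to $\tau'$. It satisfies (c) because masses change at most by a factor two. So every point of $U$ is good.

As $T$ is connected, all its points are good, and we put $\sigma\bt\tau=\Sigma_\tau(\sigma)$. Step 3 shows that this map is holomorphic. It also gives $d(\sigma\bt\tau,\sigma\bt\tau')\leq\frac1\pi\log2$ for $\tau,\tau'\in U$. Joining $\tau$ to $\mu$ by finitely many such neighborhoods proves the last claim. Finally, $\sigma_y\bt\tau=L_y(\tau)$ follows from (a) by uniqueness of lifts.
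\end{proof}

\subsection{Functoriality}
A second application of the Liouville property carries Proposition \ref{large}(3) from the cusp to all of $B$.

\begin{prop}\label{functorial}
Let $\tau\in\Stab(Y)$ and $\tau'\in\Stab(Y')$ lie in large volume components. For every Fourier--Mukai functor $\Phi\colon\Db(Y)\to\Db(Y')$ and every $\sigma\in B$,
\[
\delta^\pm(\id\times\Phi;\sigma\bt\tau,\sigma\bt\tau')\leq\delta^\pm(\Phi;\tau,\tau').
\]
\end{prop}

\begin{proof}
We may assume $\Phi\neq0$. We claim that the left hand side is bounded above on $B$. By the last statement of Theorem \ref{extension}, it suffices to see this when $\tau$ and $\tau'$ are the base points $\mu$ and $\mu'$. The kernels for which the claim holds form a thick subcategory of $\Db(Y\times Y')$. For a kernel $A\bt A'$ the functor $\id\times\Phi$ is $E\mapsto\Phi_AE\bt A'$, and the claim follows from parts (1) and (3) of Proposition \ref{large}. These kernels generate, so the claim holds in general.

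By Proposition \ref{psh} and (L), the left hand side is independent of $\sigma$. We evaluate it at $\sigma_y$. By \eqref{asymptotic} and Proposition \ref{large}(3) it is at most $\delta^\pm(\Phi;\tau,\tau')+o(1)$ as $y\to\infty$.
\end{proof}

Taking $\Phi=\id$ and $\tau=\tau'$, we see that $\sigma\bt\tau$ does not depend on the base point $\mu\in T$.

\begin{cor}\label{sharp}
Let $\sigma\in B$ and $\tau,\tau'\in T$.
\begin{enumerate}
\item If $F$ is $\sigma$-semi-stable and $G$ is $\tau$-semi-stable, then $F\bt G$ is semi-stable of phase $\phi(F)+\phi(G)$.
\item $d(\sigma\bt\tau,\sigma\bt\tau')=d(\tau,\tau')$.
\item $\|Z_\sigma\bt W\|_{\sigma\bt\tau}=\|W\|_\tau$ for all $W\in N(Y)^*$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply the proposition to the functor $\Db(pt)\to\Db(Y)$ which sends $\IC$ to $G$. Part (1) gives the inequalities $\geq$ in (2) and (3). The inequality $\leq$ in (2) is the case $\Phi=\id$.

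For $\leq$ in (3), let $E$ be stable for $\sigma\bt\tau$. It remains stable for $\sigma\bt(\tau+tW)$ if $t>0$ is small. By (2) and Lemma \ref{linear}, its phase changes by at most $-\frac1\pi\log(1-t\|W\|_\tau)$. Differentiating at $t=0$ gives
\[
\Big|\Im\frac{(Z_\sigma\bt W)(E)}{(Z_\sigma\bt Z_\tau)(E)}\Big|\leq\|W\|_\tau.
\]
Now multiply $W$ by complex numbers of modulus one.
\end{proof}

\subsection{The main theorem}
We say that an object $F$ has \emph{divisibility one} if $\chi(A\otimes F)=1$ for some object $A$. Examples are skyscraper sheaves and line bundles.

\begin{thm}\label{main}
Let $X$ be a projective K3 surface and $T\subset\Stab(Y)$ a large volume component. There is a holomorphic map
\[
\Stab^\dagger(X)\times T\longrightarrow\Stab(X\times Y),\qquad(\sigma,\tau)\mapsto\sigma\bt\tau,
\]
into a large volume component, with the following properties.
\begin{enumerate}
\item The central charge of $\sigma\bt\tau$ is $Z_\sigma\bt Z_\tau$.
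\item If $F$ is $\sigma$-semi-stable and $G$ is $\tau$-semi-stable, then $F\bt G$ is semi-stable of phase $\phi(F)+\phi(G)$. It is stable if $F$ and $G$ are stable of divisibility one.
\item Let $\Phi\colon\Db(X)\to\Db(X')$ be an equivalence of K3 surfaces respecting the distinguished components. Let $\Psi\colon\Db(Y)\to\Db(Y')$ be an equivalence mapping $T$ to a large volume component. Then
\[
(\Phi\times\Psi)_*(\sigma\bt\tau)=\Phi_*\sigma\bt\Psi_*\tau.
\]
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{k3liouville} and Theorem \ref{extension}, the map is defined on $\Sred(X)\times T$.

\emph{Step 1: Extension to $\Stab^\dagger(X)$.} Let $\sigma$ be reduced, and put
\[
Z_0=Z_\sigma\bt Z_\tau,\qquad W=\overline Z_\sigma\bt Z_\tau.
\]
The complex conjugate of $W$ is $Z_\sigma\bt\overline Z_\tau$, and $\|\overline Z_\tau\|_\tau=1$. So $\|W\|_{\sigma\bt\tau}=1$ by Corollary \ref{sharp}(3). Using \eqref{disc} and Lemma \ref{linear}, we define
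\[
(\sigma+u\overline Z_\sigma)\bt\tau=\Sigma_u:=(\sigma\bt\tau)+uW\qquad(|u|<1).
\]
This map is continuous and satisfies (1), so it is holomorphic. By uniqueness of lifts it agrees with $M$ on all of $\Stab^\dagger(X)\times\{\mu\}$. Likewise, for $y\gg0$ its value at $(\lambda_z,\mu_z)$ is the stability condition of Proposition \ref{large}(4). Hence its image lies in a large volume component.

\emph{Step 2: Semi-stability of exterior products.} The stability conditions $\sigma+u\overline Z_\sigma$ all have the same semi-stable objects. By Corollary \ref{sharp}(1), the object $E=F\bt G$ is $\Sigma_0$-semi-stable. We have to show that it is $\Sigma_u$-semi-stable for all $u$. The formula for its phase then follows by continuity.

The form $Q=|Z_0|^2-|W|^2$ is non-negative on $\Sigma_0$-semi-stable objects. Choose a second form $Q_0$ with this property which is negative definite on $\ker Z_0$. On the kernel of $Z_u=Z_0+uW$ we have $Q=-(1-|u|^2)|W|^2\leq0$, with equality only inside $\ker Z_0$. Fix $r<1$. By compactness, for all small $\eps>0$ the form $Q+\eps Q_0$ is negative definite on $\ker Z_u$ for every $|u|\leq r$. We apply Theorem \ref{deform} and let $\eps\to0$. This shows that $Q\geq0$ on $\Sigma_u$-semi-stable objects.

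In other words, for a $\Sigma_u$-semi-stable object the ratio $\xi=W/Z_u$ lies in the closed disc $\{|\xi|\leq|1-u\xi|\}$. Since $|W(E)|=|Z_0(E)|$, the point $\xi(E)$ lies on the boundary circle. If $E$ is $\Sigma_u$-semi-stable, then $\xi(E)$ is a convex combination, with positive weights, of the ratios of its stable factors. So all these ratios are equal. The factors therefore remain stable of a common phase for $u'$ near $u$, and $E$ remains semi-stable. Thus the set of $u$ for which $E$ is semi-stable is open and closed.

\emph{Step 3: Stability.} Let $F$ and $G$ be stable of divisibility one, and let $E'\subset F\bt G$ be a stable subobject of the same phase. All three objects $F$, $G$, $E'$ remain stable near $(\sigma,\tau)$. There the pluriharmonic function $\phi(E')-\phi(F\bt G)$ is non-positive by Step 2, and it vanishes at $(\sigma,\tau)$. Hence it vanishes identically. The ratio of the two central charges is then holomorphic and real, so it is a constant $c\in(0,1]$. By bilinearity,
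\[
(W_1\bt W_2)(E')=c\,W_1(F)\,W_2(G)\quad\text{for all }W_1\in N(X)^*,\ W_2\in N(Y)^*.
\]
Take $W_j=\chi(A_j\otimes-)$ with $W_1(F)=W_2(G)=1$. Then $c$ is an integer, so $E'=F\bt G$.

\emph{Step 4: Equivalences.} By uniqueness of lifts, it suffices to check (3) at one point, and we may treat $\Phi$ and $\Psi$ separately. For $\Phi$ take $\tau=\mu$, and use that $M$ commutes with equivalences. For $\Psi$ take $\sigma$ reduced, and apply Proposition \ref{functorial}.
\end{proof}

\section{Hilbert schemes of points}\label{sec:hilb}

Since the product lands in a large volume component, Theorem \ref{main} can be iterated.

\begin{cor}\label{iterate}
For projective K3 surfaces $X_1,\dots,X_n$ there is a holomorphic map
\[
\prod_j\Stab^\dagger(X_j)\longrightarrow\Stab\Big(\prod_jX_j\Big),\qquad(\sigma_j)\mapsto\sigma_1\bt\dots\bt\sigma_n,
\]
satisfying the analogues of (1)--(3) in Theorem \ref{main}. It commutes with permutations of the factors.
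\end{cor}

\begin{proof}
Only the last claim needs proof. By Proposition \ref{large}(4), the value at $(\lambda_z,\dots,\lambda_z)$ is the stability condition of the product embedding. This does not depend on the order of the factors. The claim follows by uniqueness of lifts.
\end{proof}

By \cite{BKR} and \cite{Hai}, the category $\Db(X^{[n]})$ is equivalent to the equivariant derived category $\Db_{S_n}(X^n)$. Let $\mathrm{Forg}\colon\Db(X^{[n]})\to\Db(X^n)$ be the resulting forgetful functor. Ploog \cite{Plo} associates to $\Phi\in\Aut(\Db(X))$ an auto-equivalence $\Phi^{[n]}$ of $\Db(X^{[n]})$ with $\mathrm{Forg}\circ\Phi^{[n]}\cong\Phi^{\times n}\circ\mathrm{Forg}$.

\begin{thm}\label{hilb}
Let $X$ be a projective K3 surface and $\sigma\in\Stab^\dagger(X)$. The data
\[
Z^{[n]}=Z_\sigma^{\bt n}\circ\mathrm{Forg},\qquad\kp^{[n]}(\phi)=\{E\mid\mathrm{Forg}(E)\in\kp_{\sigma^{\bt n}}(\phi)\}
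\]
define a stability condition $\sigma^{[n]}\in\Stab(X^{[n]})$ with a mass-Hom bound. The map $\sigma\mapsto\sigma^{[n]}$ is holomorphic and injective, and $(\Phi_*\sigma)^{[n]}=\Phi^{[n]}_*\sigma^{[n]}$ for all $\Phi\in\Aut^\dagger(\Db(X))$.
\end{thm}

\begin{proof}
By Corollary \ref{iterate}, the stability condition $\sigma^{\bt n}$ is $S_n$-invariant. An invariant stability condition induces a pre-stability condition on the equivariant category through the forgetful functor (\cite[Prop.\ 2.2.3]{Pol}, \cite{MMS}). Its central charge is numerical, since $\mathrm{Forg}$ has an adjoint. The functor $\mathrm{Forg}$ is faithful and preserves masses. So $\sigma^{[n]}$ inherits the mass-Hom bound, and with it the support property on $N(X^{[n]})$. Holomorphy and equivariance follow from Corollary \ref{iterate}.

Suppose that $\sigma^{[n]}=\sigma'^{[n]}$, and let $F$ be $\sigma$-semi-stable of phase $\phi$. The object $F^{\bt n}$ has a natural linearization. Hence it is semi-stable of phase $n\phi$ for both $\sigma^{\bt n}$ and $\sigma'^{\bt n}$. Let $F_+\to F$ be the first Harder--Narasimhan factor for $\sigma'$. The map $F_+^{\bt n}\to F^{\bt n}$ is non-zero, so $n\phi^+_{\sigma'}(F)\leq n\phi$. Dually $n\phi^-_{\sigma'}(F)\geq n\phi$. Thus $\sigma$ and $\sigma'$ have the same slicing. Now $Z_\sigma(F)$ and $Z_{\sigma'}(F)$ have the same argument and the same $n$-th power, so $\sigma=\sigma'$.
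\end{proof}

In particular we obtain a map
\[
KM_0(X)\longrightarrow\Aut(\Db(X^{[n]}))\setminus\Stab(X^{[n]})/\IC.
\]

\begin{rem}
We used a single cusp in the construction, but the result sees all standard cusps. Let $v$ be an isotropic Mukai vector of divisibility one and let $\sigma$ be $v$-general. By \cite{Har}, the $\sigma$-stable objects $E_a$ of class $v$ are parametrized by the Fourier--Mukai partner $X'$ belonging to the cusp $[v]$. By Corollary \ref{iterate}, all objects $E_{a_1}\bt\dots\bt E_{a_n}$ with $a_j\in X'$ are $\sigma^{\bt n}$-stable.
\end{rem}

\begin{rem}
The family $\sigma^{[n]}$ corresponds to the symmetric orbifold. The K\"ahler moduli space of $X^{[n]}$ has one more parameter, which belongs to the exceptional divisor. By the support property, each $\sigma^{[n]}$ can be deformed a little in that direction. We do not determine how far these deformations extend.
\end{rem}

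\section{Appendix: Products with the projective line}

Here we prove Proposition \ref{line}, using only Section \ref{sec:families}. For rational $\sigma$, products with a curve are due to Liu \cite{Liu}. We need the support property on all of $N(\IP^1\times V)$ and estimates that are uniform in $\sigma$, so we give a direct construction. We will use the following criterion.

\begin{lem}[{\cite[Sec.\ 2.2]{LMPSZ}}]\label{equal}
Two pre-stability conditions with the same central charge are equal if their slicings satisfy $\kp((0,1])\subset\kp'((-1,2])$.
\end{lem}

\subsection{Gluing}
Fix $\sigma=(Z,\kp)\in\Stab(V)$ and $k\in\IZ$. Every $E\in\Db(\IP^1\times V)$ sits in Beilinson's triangle
\begin{equation}\label{beilinson}
\ko(k)\bt R_kE\longrightarrow E\longrightarrow\ko(k-1)[1]\bt R_{k+1}E.
\end{equation}
Hence $N(\IP^1\times V)\cong N(V)^2$ and
\[
Z_z(E)=(z-k)\,Z(R_kE)-(z-k+1)\,Z(R_{k+1}E).
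\]
The next lemma is an instance of gluing (cf.\ \cite{CP}).

\begin{lem}\label{glue}
The categories $\kq_k(\psi)$ form a slicing. For $z\in(k-1,k)$, the charge $Z_z$ and the slicing $\phi\mapsto\kq_k(\phi-1)$ form a stability condition.
\end{lem}

\begin{proof}
There are no negative Ext-groups between $\ko(k)$ and $\ko(k-1)[1]$, so \eqref{beilinson} gives the required vanishing of morphisms. Next, $E$ is the cone of a morphism $\ko(k-1)\bt R_{k+1}E\to\ko(k)\bt R_kE$, which amounts to a pair of morphisms $R_{k+1}E\to R_kE$. Let $\psi$ be the largest phase occurring in these two objects. Both morphisms restrict to the Harder--Narasimhan factors of phase $\psi$. The $3\times3$ lemma gives a triangle $E'\to E\to E''$ with $E'\in\kq_k(\psi)$, such that $R_kE''$ and $R_{k+1}E''$ consist of the remaining factors. Induction gives a Harder--Narasimhan filtration.

For $z\in(k-1,k)$ both coefficients in the formula for $Z_z$ are negative. So $Z_z$ is compatible with the shifted slicing, and the support property follows from that of $\sigma$.
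\end{proof}

\subsection{The estimate}
Let $z\in\IH_k$, and drop the index $k$ from $\alpha$, $\beta$ and $\theta$. We call a stability condition $(Z_z,\kp')$ \emph{$\eps$-adapted} if
\[
\kp'(\phi)\subset\kq_k([\phi-\beta-\eps,\phi-\alpha+\eps])\quad\text{for all }\phi.
\]
Passing to orthogonals, we see that this is equivalent to
\begin{equation}\label{dual}
\kq_k(\psi)\subset\kp'([\psi+\alpha-\eps,\psi+\beta+\eps])\quad\text{for all }\psi.
\end{equation}
For $\eps=0$ this is condition \eqref{window}, and we say \emph{adapted}.

\begin{lem}\label{estimate}
If $\theta+2\eps<1$, every $\eps$-adapted stability condition is adapted. Its semi-stable objects satisfy
\begin{align}
|Z_z(E)|&\geq\cos^2\!\big(\tfrac{\pi\theta}2\big)\big(|z-k|\,m_\sigma(R_kE)+|z-k+1|\,m_\sigma(R_{k+1}E)\big),\label{massbound}\\
|Z_z(E)|&\geq|Z_{\bar z}(E)|.\label{schwarz}
\end{align}
\end{lem}

\begin{proof}
Let $E\in\kp'(\phi)$. Let $E_1\to\dots\to E_n=E$ be its filtration for $\kq_k$, with factors $A_j$ of phases $\psi_1>\dots>\psi_n$. Then
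\[
Z_z(A_j)=e^{i\pi\psi_j}\big(a_j(z-k)-b_j(z-k+1)\big),
\]
where $a_j,b_j\geq0$, $\sum a_j=m_\sigma(R_kE)$ and $\sum b_j=m_\sigma(R_{k+1}E)$. The bracket has argument $\pi\gamma_j$ with $\gamma_j\in[\alpha,\beta]$.

By \eqref{dual}, all $A_j$ lie in $\kp'((\phi-1,\phi+1))$. The triangles $E_j\to E\to E/E_j$ then show that $E_j\in\kp'((\phi-1,\phi])$ and $E/E_j\in\kp'([\phi,\phi+1))$. In particular
\begin{equation}\label{partial}
\Im\big(e^{-i\pi\phi}Z_z(E_j)\big)\leq0\quad\text{for all }j.
\end{equation}
The $\kp'$-phases of $A_1=E_1$ are at most $\phi$. By \eqref{dual} they lie in an interval of length less than one which contains $\psi_1+\gamma_1$. Therefore $\psi_1+\gamma_1\leq\phi$, and so $\psi_1\leq\phi-\alpha$. In the same way $\psi_n+\gamma_n\geq\phi$, and so $\psi_n\geq\phi-\beta$. This proves that the stability condition is adapted.

Put $u_j=e^{-i\pi\phi}Z_z(A_j)$. Its argument is $\pi d_j$, where $d_j=\psi_j+\gamma_j-\phi\in[-\theta,\theta]$. The sum of the $u_j$ is the real number $|Z_z(E)|$, and by \eqref{partial} the partial sums have non-positive imaginary part. So we can cut the $u_j$ into positive multiples and group the pieces as follows. Each group is either a single positive real number, or a pair $su_j,\ tu_l$ with $j<l$, $d_j<0<d_l$ and real sum.

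For such a pair put $D=d_l-d_j>0$ and $\Psi=\psi_j-\psi_l>0$. Then
\[
D+\Psi=\gamma_l-\gamma_j\leq\theta<1.
\]
The two vectors thus enclose an angle of at most $\pi\theta$ around the positive real axis, so that
\[
su_j+tu_l\geq\cos\big(\tfrac{\pi\theta}2\big)\,(s|u_j|+t|u_l|).
\]
Summing over the groups gives $|Z_z(E)|\geq\cos(\frac{\pi\theta}2)\sum|u_j|$. The same elementary inequality gives $|u_j|\geq\cos(\frac{\pi\theta}2)(a_j|z-k|+b_j|z-k+1|)$, and \eqref{massbound} follows.

Finally, $|Z_{\bar z}(E)|=|\sum_je^{-2\pi i\psi_j}u_j|$. These rotations change the angle in a pair from $\pi D$ to $\pi(D+2\Psi)$, and
\[
\cos\pi D-\cos\pi(D+2\Psi)=2\sin\pi(D+\Psi)\,\sin\pi\Psi\geq0.
\]
So the modulus of the sum of each group does not increase. This proves \eqref{schwarz}.
\end{proof}

\subsection{Proof of Proposition \ref{line}}\mbox{}

\emph{Existence and uniqueness.} Two adapted stability conditions have distance at most $\theta<1$, so they agree by Lemma \ref{equal}. Suppose that one exists for $(z,\sigma)$. Deform it to the central charge belonging to a nearby point of $\IH_k\times\Stab(V)$. The result is $\eps$-adapted with $\eps$ small, hence adapted by Lemma \ref{estimate}. So existence is an open condition, and the dependence on $(z,\sigma)$ is continuous.

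For fixed $\sigma$, inequality \eqref{massbound} gives the support property with a constant that is uniform on compact subsets of $\IH_k$. By Lemma \ref{linear}, the deformation just used is possible over a locally uniform radius. So existence is also a closed condition on $z$. It holds for real $z$ by Lemma \ref{glue}, and hence on all of $\IH_k$.

\emph{Independence of $k$.} Let $z\in\IH$, and let $\kp'$ and $\kp''$ be the slicings obtained for $k$ and $k+1$. Note that $\beta_{k+1}=\alpha_k+1$ and $\alpha_{k+1}>\alpha_k$. For $F\in\kp(\psi)$, both $\ko(k-1)[1]\bt F$ and $\ko(k)[1]\bt F$ lie in $\kq_{k+1}(\psi)$. By \eqref{dual} they lie in $\kp''([\psi+\alpha_{k+1},\psi+\alpha_k+1])$. The central charge of the second object points to the upper end of this interval, so $\ko(k)\bt F\in\kp''(\psi+\alpha_k)$.

For $E\in\kp'(\phi)$, the triangle \eqref{beilinson} and condition \eqref{window} now give $E\in\kp''([\phi-\theta_k,\phi+1])$. By Lemma \ref{equal}, $\kp'=\kp''$.

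\emph{Property (1).} For semi-stable $E$ put $g=\partial_zZ_z(E)/Z_z(E)$. Since $Z_z$ is affine in $z$, inequality \eqref{schwarz} reads $|1-2iyg|\leq1$. Hence $|g|\leq1/y$ and $-1/y\leq\Im g\leq0$.

\emph{Property (2).} Tensoring with $\ko(-1)$ maps $\kq_{k+1}$ to $\kq_k$, and $Z_z(E(-1))=Z_{z+1}(E)$. By uniqueness and independence of $k$, we get $\phi_z^\pm(E(-1))=\phi^\pm_{z+1}(E)$. Now apply Lemma \ref{variation} to the segment from $z$ to $z+1$, and use the bound on $\Im g$.

\emph{Property (3).} This follows from \eqref{massbound} and the subadditivity of mass.

\emph{Property (4).} For $F\in\kp(\phi)$, the object $\ko_x\bt F$ lies in $\kq_k(\phi)$ for every $k$. So its phases lie in every interval $[\phi+\alpha_k,\phi+\beta_k]$. We have $\alpha_k\to1$ for $k\to\infty$, and $\beta_k\to1$ for $k\to-\infty$.

\emph{Property (5).} We may assume that $\delta=\delta^\pm(\Phi;\sigma,\sigma')$ is finite. Let $f(z)$ be the left hand side. The functor $\id\times\Phi$ commutes with all $R_k$, so \eqref{window} and \eqref{dual} give
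\[
f(z)\leq\delta+\theta_k(z)\quad\text{for every }k.
\]
Thus $f$ is bounded above on $\IH$, and its upper limit at each point of $\IR\setminus\IZ$ is at most $\delta$. It is subharmonic by Proposition \ref{psh}. The remaining boundary points form a countable set, so the extended maximum principle \cite[Thm.\ 3.6.9]{Ran} gives $f\leq\delta$. \qed

\begin{thebibliography}{LMPSZ25}

\bibitem[BB66]{BB} W.~L. Baily and A.~Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem[BMS16]{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016), 869--933.

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007), 317--345.

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008), 241--291.

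\bibitem[BKR01]{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem[Che26]{Che} Y.~Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.

\bibitem[CP10]{CP} J.~Collins and A.~Polishchuk, \emph{Gluing stability conditions}, Adv. Theor. Math. Phys. 14 (2010), 563--607.

\bibitem[Fan26]{Fan} Y.-W. Fan, \emph{Special Lagrangians and Bridgeland stable objects beyond geometric stability conditions: the product case}, arXiv:2602.03041.

\bibitem[HS24]{HS} F.~Haiden and B.~Sung, \emph{The stability manifold of $E\times E\times E$}, arXiv:2410.08028.

\bibitem[Hai01]{Hai} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001), 941--1006.

\bibitem[HLR25]{HLR} D.~Halpern-Leistner and A.-A. Robotis, \emph{The space of augmented stability conditions}, preprint, 2025.

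\bibitem[Har12]{Har} H.~Hartmann, \emph{Cusps of the K\"ahler moduli space and stability conditions on K3 surfaces}, Math. Ann. 354 (2012), 1--42.

\bibitem[Ike21]{Ike} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021), 136--157.

\bibitem[Li26]{Li} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[LLL+26]{LLL} C.~Li, Zhiyu Liu, Ziqi Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

\bibitem[LMPSZ25]{LMPSZ} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem[Liu21]{Liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021), 135--157.

\bibitem[Ma09]{Ma} S.~Ma, \emph{Fourier--Mukai partners of a K3 surface and the cusps of its K\"ahler moduli}, Internat. J. Math. 20 (2009), 727--750.

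\bibitem[MMS09]{MMS} E.~Macr\`i, S.~Mehrotra and P.~Stellari, \emph{Inducing stability conditions}, J. Algebraic Geom. 18 (2009), 605--649.

\bibitem[Orl09]{Orl} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. 9 (2009), no.~1.

\bibitem[Plo07]{Plo} D.~Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. 216 (2007), 62--74.

\bibitem[Pol07]{Pol} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007), 109--134.

\bibitem[Ran95]{Ran} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\end{thebibliography}

\end{document}
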